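# Deterministic Dynamic Maximal Matching in Subpolynomial Update Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that a maximal matching of a fully dynamic $n$-vertex graph can be maintained deterministically in $O(n^\varepsilon)$ amortized update time, for every constant $\varepsilon>0$. The best previous bound against an adaptive adversary, with or without randomization, was $n^{1/2+o(1)}$ [CKS26], which improved the $\tilde O(n^{8/9})$ and $\tilde O(n^{3/4})$ bounds of [BBKS25].

We cover the dense part of the graph by nearly regular expanders and keep each of them perfectly matched. Each expander can lend vertices to the rest of the graph at low cost. This lets us replace it by a few representatives and recurse.

## 1 Introduction

A matching is *maximal* if every edge of the graph has a matched endpoint. In the fully dynamic problem, a graph on $n$ vertices starts empty and undergoes edge insertions and deletions, and we must maintain a maximal matching explicitly. Scanning the neighbors of each newly unmatched vertex takes $O(n)$ time per update.

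**Dynamic Maximal Matching.** Ivković and Lloyd [IL93] and Neiman and Solomon [NS13] gave deterministic algorithms that are faster on sparse graphs. Baswana, Gupta and Sen [BGS11] obtained $O(\log n)$ amortized update time on all graphs, and Solomon [Sol16] obtained $O(1)$. These last two algorithms are randomized and need an *oblivious* adversary, whose updates do not depend on the matching.

**The Square-Root Barrier.** Bernstein, Bhattacharya, Kiss and Saranurak [BBKS25] gave the first sublinear bounds against an *adaptive* adversary: $\tilde O(n^{8/9})$ deterministically and $\tilde O(n^{3/4})$ with randomization. They observed that their approach cannot beat $\sqrt n$ on dense graphs, and asked for either a faster algorithm or a conditional lower bound. Chuzhoy, Khanna and Song [CKS26] then reached $n^{1/2+o(1)}$ deterministically. For maximal independent set, polynomial conditional lower bounds against adaptive adversaries are known [BBFKS25].

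We show that maximal matching has no polynomial barrier.

**Theorem 1.1.** *For every constant $\varepsilon>0$, there is a deterministic algorithm that, after $\tilde O(n)$ initialization time, explicitly maintains a maximal matching of a fully dynamic $n$-vertex graph in $O(n^\varepsilon)$ amortized update time.*

Letting $\varepsilon$ tend to zero slowly enough gives update time $n^{o(1)}$. We do not obtain a polylogarithmic or a worst-case bound.

### Techniques

**Earlier Approaches.** The algorithms of [BBKS25, CKS26] match almost all of a structured vertex set and repair maximality on the rest. We keep this plan, the recursion over degree scales of [CKS26], and the idea that a high-degree vertex may steal an already matched neighbor [BGS11, CKS26]. Both algorithms pay for scanning the vertices that their structured matching misses. Our structured matching misses none.

**Our Tools.** We rely on deterministic expander decomposition [CGL+20, LS21] and on the directed expander machinery of [BPS20]. Our load balancer is a local search in the style of [SW20], and our pruning argument follows the pattern of [SW19]. Two ideas come from extremal graph theory: dense graphs contain regular subgraphs [Pyb85], and a graph can be built to stay perfectly matchable after many different vertex removals [Mon19].

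**Organization.** Sections 2 and 3 give preliminaries and a load-balancing tool. Section 4 is an overview. Section 5 maintains perfect matchings in expanders, and Section 6 proves Theorem 1.1.

## 2 Preliminaries

**Notation.** Fix a small constant $\varepsilon>0$, let $n$ be large, and put $k=n^\varepsilon$. We write $\mathrm{poly}(k)$ for $k^{O(1)}$ with an **absolute** exponent, so it suffices to achieve update time $\mathrm{poly}(k)$. Other hidden constants, including exponents of logarithms, may depend on $\varepsilon$. The letter $\gamma$ denotes a factor $n^{o(1)}$ that may differ between occurrences.

We omit floors and ceilings of large numbers and store weights with $O(\log n)$ bits. The number of edges of $H$ between $S$ and $T$ is $e_H(S,T)$.

**Sampling.** We use the method of pessimistic estimators for Chernoff bounds.

**Fact 2.1** ([Rag88]). *Consider independent finitely valued variables $\xi_i$ and $\mathrm{poly}(n)$ sums $F=\sum_i g_i(\xi_i)$, where the terms of $F$ lie in $[0,c_F]$. In deterministic time near-linear in the input size, one can find an outcome in which every $F$ is within $O(\sqrt{c_F\,\mathbb E[F]\log n}+c_F\log n)$ of its mean.*

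Every random choice below is made deterministically by applying Fact 2.1 to the sums that we go on to use.

**Expanders.** A weighted graph, multigraph or digraph on $N$ vertices has *expansion* $\chi$ if the edges leaving each vertex set $S$ have total weight at least $\chi\min\{|S|,N-|S|\}$.

**Theorem 2.2** ([LS21, Corollary 2.5], with uniform demands). *Given $\delta\in(0,1)$ and an $m$-edge graph on $V$ with polynomially bounded weights, one can deterministically partition $V$ in time $\gamma(m+|V|)$ so that each part induces expansion $\delta/\gamma$ and the total weight between parts is at most $\delta|V|$.*

**Theorem 2.3** ([BPS20]). *Let a directed multigraph have $N\in[k,n]$ vertices, in- and out-degrees at most $\Delta\le\mathrm{poly}(n)$, and expansion $\Delta/\gamma$. Under arc deletions, one can deterministically maintain a shrinking vertex set, the core, in total time $\gamma\Delta N$. After $t$ deletions the core misses at most $\gamma t/\Delta$ vertices. A path of length at most $\gamma$ from any core vertex to any other can be reported in time $\gamma$.*

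This is the composition of two results of [BPS20]. Directed expander pruning removes a set of volume at most $\gamma t$ so that the rest keeps conductance $1/\gamma$. The structure Path-Inside-Expander answers path queries under that promise. Since all initial degrees are at least $\Delta/\gamma$, at most $\gamma t/\Delta$ vertices are pruned or isolated.

**Buckets.** By the logarithmic method [BS80], a dynamic set can be kept in $O(\log n)$ *buckets*. A bucket only loses elements until it is rebuilt. The total size of all rebuilt buckets is $O(\log n)$ times the number of insertions.

## 3 Local Load Balancing and Short Paths

Consider a bipartite multigraph of maximum degree at most $\Delta$ between at most $n$ *placers* and at most $n$ *bins*. Each edge has an offset $o(e)\in\{0,6\}$. Each placer owns at most $2D$ *tokens*, which it may put on its edges, possibly several on one edge. The *load* of a bin is the number of tokens on its edges. Updates arrive in batches, and each update inserts or deletes an edge or a token.

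**Lemma 3.1.** *Let $\eta\le1/\log n$ and $\eta^{-5}\le D\le\Delta$. Suppose every placer has degree at least $3\eta\Delta$ after each batch. We can maintain a placement of tokens and integer bin heights $h(v)\in[0,4/\eta]$ with the following properties, where an edge $e$ at bin $v$ has cost $c(e)=h(v)+o(e)$.*

1. *Each placer has at most $\eta D$ unplaced tokens.*
2. *Each bin satisfies $|\min\{\mathrm{load}(v),4D\}-\eta Dh(v)|\le\eta D$.*
3. *If $u$ has a token on $e$, then at most $3\eta\Delta$ edges of $u$ cost less than $c(e)-5$.*
4. *Let $\mathcal F$ be a fixed family of sets of bins, and let $\sigma\ge1/D$. If every placer always has at most $\sigma\Delta$ edges into each set, then it has at most $\sigma D\eta^{-O(1)}$ tokens in each set.*

*Each update takes $\eta^{-O(1)}$ token moves and $(\Delta/D)(1+|\mathcal F|)\eta^{-O(1)}$ time, amortized. The exponents are absolute.*

*Proof.* Let $g=\eta^4D$. Each placer $u$ stores a threshold $\lambda(u)$. After a batch, repeatedly apply the first applicable rule.

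- **R1.** If $h(v)$ differs by at least $1$ from $\min\{\mathrm{load}(v),4D\}/(\eta D)$, move it one step toward that value.
- **R2.** If the edges of $u$ have seen $\eta\Delta$ insertions, deletions or cost changes since $\lambda(u)$ was set, reset $\lambda(u)$ to their $(2\eta\Delta)$-th smallest cost.
- **R3.** If $u$ has at least $g$ unplaced tokens, split $\eta\Delta$ of its edges of cost at most $\lambda(u)$ into $g$ equal groups. Put a token on a random edge of each group. Before every $\eta^{-6}$-th such step of $u$, withdraw all its tokens.
- **R4.** If a token of $u$ is on an edge of cost greater than $\lambda(u)+5$, withdraw it.

When R2 does not apply, at least $\eta\Delta$ edges of $u$ cost at most $\lambda(u)$, and at most $3\eta\Delta$ cost less. So R3 is well defined, and (1)–(3) hold when no rule applies.

One step of R3 puts $O(g\sigma/\eta+\log n)$ tokens into each set of $\mathcal F$. Tokens from at most $\eta^{-6}$ steps of $u$ coexist. This proves (4), and shows that an edge carries at most $\eta^{-6}$ tokens.

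Suppose $t$ updates have caused $m$ placements and withdrawals so far. There have been at most $m/(\eta D)$ height changes, and hence at most $(t+\Delta m/(\eta D))/(\eta\Delta)$ applications of R2.

Call a withdrawal by R4 and the next placement of that token a *good pair* if $\lambda(u)$ is not reset between them. Since R3 has priority over R4, at most $g$ tokens withdrawn by R4 are waiting at any reset. The periodic withdrawals in R3 number $O(\eta^2m)$. Thus $O(\eta^{-6}t+\eta^2m)$ moves lie outside good pairs.

Consider the nonnegative potential
$$\sum_v\sum_{i=1}^{\mathrm{load}(v)}\frac{\min\{i,4D\}}{\eta D}+\sum_{\text{placed tokens}}o(e).$$
Each move changes it by $O(1/\eta)$. A good pair decreases it by at least $(\lambda+5)-(\lambda+2)$. Hence $m=O(\eta^{-7}t+\eta m)$, so $m=O(\eta^{-7}t)$.

Each application of R1–R3 takes $\Delta(1+|\mathcal F|)\eta^{-O(1)}$ time, including finding the tokens to which R4 now applies. The time bound follows. ∎

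**Lemma 3.2.** *Let $\delta\in(0,1)$, $\eta\le\delta^2/(100\log n)$ and $0<\Lambda\le3D$. Suppose some bin has load at least $\Lambda+\delta D$. Then there are nonempty bin sets $T\subseteq T^+$ such that:*

- *$|T^+|\le(1+\delta)|T|$, and all bins of $T$ have load at least $\Lambda$;*
- *each member of the set $S$ of placers with a token in $T$ has at most $3\eta\Delta$ edges to bins outside $T^+$.*

*These sets can be found in time $\tilde O(\Delta|T|+1/\eta)$.*

*Proof.* Let $T_i=\{v:h(v)\ge i\}$. For $\Lambda/(\eta D)+1\le i\le(\Lambda+\delta D)/(\eta D)-1$, the set $T_i$ is nonempty and its loads are at least $\Lambda$. This range has length $\delta/\eta-2$, and there are at most $n$ bins. So some $i$ in it satisfies $|T_{i-11}|\le(1+\delta)|T_i|$. Take $T=T_i$ and $T^+=T_{i-11}$, and apply Lemma 3.1(3). ∎

**Lemma 3.3.** *Let a digraph with at most $n$ nodes and in- and out-degrees at most $\Delta$ undergo changes to its nodes, its arcs, and a set of marked nodes. Suppose that at every query, each set $S$ of marked nodes has at least $\phi\Delta|S|$ leaving arcs. Then we can report a simple path of length $O(\phi^{-2}\log n)$ from any given node to an unmarked node. The amortized time per operation is a fixed polynomial in $\Delta\phi^{-1}\log n$.*

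*Proof.* Put $\delta=\phi/10$ and $\eta=\delta^2/(100\log n)$. Replicate the arcs so that $D:=\Delta\ge\eta^{-5}$. Every node is a bin. Every marked node is also a placer with $D$ tokens. It has an edge of offset $6$ for each outgoing arc, and $\Delta$ edges of offset $0$ to its own bin. Apply Lemma 3.1 with degree bound $2\Delta$.

Suppose some load is at least $(1-\delta)D$. Lemma 3.2 with $\Lambda=(1-2\delta)D$ gives $|S|\ge(1-2\delta)|T|$. The edges of offset $0$ force $S\subseteq T^+$, so $|T^+\setminus S|\le4\delta|S|$. Then at most $(6\eta+4\delta)\Delta|S|<\phi\Delta|S|$ arcs leave $S$, a contradiction.

So every marked node $u$ has a token on some arc $(u,v)$. Lemma 3.1(3) gives $h(u)\ge h(v)+6-5$. Following such arcs strictly decreases the height. ∎

**Corollary 3.4.** *Let a fully dynamic digraph have in- and out-degrees at most $\Delta\le\mathrm{poly}(k)$. Suppose that at every query it has between $k$ and $n$ nodes and expansion $\Delta/\gamma$. Then we can report a simple path of length at most $\gamma$ between any two nodes, in $\mathrm{poly}(k)$ amortized time per operation.*

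*Proof.* Run Theorem 2.3 on a snapshot, passing on only the deletions. Mark all nodes outside its core. If more than half of the $N$ current nodes are marked at a query, take a new snapshot. This happens only after $N/\gamma$ updates. Lemma 3.3, applied to the digraph and to its reverse, connects the two query nodes to the core. ∎

## 4 Overview of the Algorithm

This section is informal. We repeatedly reduce the maximum degree from $b$ to $b/k$. At degree $b$ we can afford about $b$ time to reprocess a vertex, provided this happens only about once per $b$ updates.

**Dense parts.** From a dense subgraph we extract nearly regular bipartite expanders, called *blocks*. We keep a block perfectly matched by switching along short alternating cycles. It loses about one vertex per $b$ deletions, so its matched vertex set is stable even though its matching changes quickly.

**Sparse parts.** What remains has an orientation of small out-degree. A vertex that still has large degree keeps a list of some of its in-neighbors, and each vertex appears in few lists. We call such a vertex a *client*, promise always to match it, and ignore its other edges.

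**Ports.** The list of a client may lie inside blocks formed at a smaller degree scale. We therefore pass a few vertices of each block, its *ports*, to the next instance, and redirect list entries to them. If the next instance matches a client to a port, the client takes its true neighbor, and the port replaces that neighbor in the block.

Few ports suffice only if few clients depend on the blocks. We arrange this by building almost all such clients into blocks themselves. The ports and the recently changed vertices are then treated in the same way, in a constant number of *layers* of decreasing size.

## 5 Decremental Perfect Matching in Expanders

**Definition 5.1.** A *block* of degree $\Delta$, where $k^2\le\Delta\le\mathrm{poly}(n)$, is a bipartite multigraph with $n_B\ge k^2$ vertices on each side, maximum degree at most $\Delta$, at least $(1-k^{-3})\Delta n_B$ edges, and expansion $\Delta/\gamma$.

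**Lemma 5.2.** *There is $\sigma=n^{-o(1)}$, determined by $\varepsilon$ and the factor $\gamma$ in Definition 5.1, for which the following holds. Suppose we are given a block and $n^{o(1)}$ vertex sets, called classes, such that every vertex has at most $\sigma\Delta$ edges into each class. Under batches of edge and vertex deletions, we can maintain:*

1. *A shrinking set of undeleted vertices, called live, with equally many on each side. It depends only on the deletions. After $t$ edge deletions and $r$ vertex deletions, at most $\gamma(t/\Delta+r+n_B/k^3)$ vertices are not live.*
2. *A perfect matching of the live vertices outside a set $Z$. The user may change $Z$ after each batch. It must consist of live vertices, equally many on each side, and be covered by $\log^4n$ classes.*

*If $Z$ undergoes $z$ insertions and removals, the matching changes at most $\gamma(n_B+t+z)$ times. The total time is $\mathrm{poly}(k)(\Delta n_B+z)$.*

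The rest of this section proves the lemma. Let $L_0,R_0$ be the original sides, let $L,R$ be their live parts, and let $N=|L|=|R|$.

### 5.1 Sparse Witnesses

Fix an explicit graph of constant degree and constant expansion on $L_0\cup R_0$, called the *template*. For each template edge we request $\beta\Delta$ paths in the block between its endpoints.

Run Theorem 2.3 on the bidirected block. Serve in turn each request whose endpoints are still in the core, and delete the edges of its path. If there are $m$ requests, at most $\gamma m/\Delta$ vertices leave the core, so $O(\beta\gamma m)$ requests remain. For a small enough $\beta=n^{-o(1)}$ this is at most $m/2$. Hence $O(\log n)$ fresh runs serve all requests.

Replace each edge by $O(\log n)$ copies to make the paths edge-disjoint. Add *dummy* edges to obtain a $\Delta_0$-regular bipartite multigraph $W_0$, where $\Delta_0=O(\Delta\log n)$. At most a $k^{-3}$ fraction of its edges are dummies. Partition its edges into *items*, namely the paths and the remaining single edges.

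Let $\Delta_j=\Delta_0/k^j$, and let $J=O(1)$ be the last index with $\Delta_J\ge k$. Obtain $W_j$ by keeping each item of $W_{j-1}$ with probability $1/k$. By Fact 2.1:

- all degrees in $W_j$ are $(1\pm k^{-1/3})\Delta_j$;
- each vertex has $O(\sigma\Delta_j)$ non-dummy edges into each class;
- each template edge retains $\Omega(\beta\Delta_j/\log n)$ paths.

Let $S\subseteq L_0$ and $T\subseteq R_0$ have equal size, and put $a=\min\{|S|,n_B-|S|\}$. The paths show that $\Omega(\beta\Delta_ja/\log n)$ edges leave $S\cup T$. By near-regularity, the numbers leaving from $S$ and from $T$ differ by at most $2k^{-1/3}\Delta_ja$. So, for some $\psi=\Theta(\beta/\log n)$,
$$e_{W_j}(S,R_0\setminus T)\ge\psi\Delta_j\min\{|S|,n_B-|S|\}.\tag{1}$$

Set
$$\theta_j=(\psi/100)^j,\qquad\delta=\theta_{J+1},\qquad\eta=\delta^3/\log n.$$

An edge is *dead* if it is a dummy, has been deleted, or has a non-live endpoint. If $W_0$ has more than $\eta\Delta_0n_B$ dead edges, we *give up* and declare all vertices non-live. Until then, $N\ge(1-\eta)n_B$.

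If some $W_j$ with $j\ge1$ has more than $4^j\eta\Delta_jn_B$ dead edges, we take the least such $j$ and resample $W_j,\dots,W_J$. By Fact 2.1, a fresh sample has at most three quarters of its allowed number of dead edges. Each edge dies only once, so $W_j$ is sampled at most $\gamma k^j$ times. All resampling changes $\gamma\Delta n_B$ edges and takes $k\gamma\Delta n_B$ time.

### 5.2 Repairing the Witnesses

Let $\mathrm{dead}_j(S)$ count the dead edges of $W_j$ at $S\subseteq L$. Let $H_0$ consist of the non-dead edges of $W_0$.

For $j\ge1$, *balancer $j$* runs Lemma 3.1 on $H_{j-1}$ with placers $L$, bins $R$, zero offsets, degree bound $4\Delta_{j-1}$, and $D=\Delta_j$. The family $\mathcal F$ consists of the classes. A placer $u$ owns $\Delta_j+\theta_j\,\mathrm{dead}_j(u)$ tokens. The graph $H_j$ consists of the non-dead edges of $W_j$, together with one copy of an edge for each token on it.

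The balancer is *overloaded* if some load is at least $(1+3\delta)\Delta_j$. If it is not, then $H_j$ has maximum degree at most $4\Delta_j$.

A *violator* for $H_j$ is a pair $S\subseteq L$, $T\subseteq R$ with
$$0<|S|=|T|\le N/2\quad\text{and}\quad e_{H_j}(S,R\setminus T)\le10\theta_{j+1}\Delta_j|S|.$$
A placer whose degree is too small for balancer $j$ forms, with any bin, a violator for $H_{j-1}$.

**Claim 5.3.** *If balancer $j$ is not overloaded, then $H_j$ has no violator. If it is overloaded, we can find a violator for $H_{j-1}$.*

*Proof.* Suppose it is not overloaded, and let $|S|=|T|\le N/2$. At least $\theta_j\,\mathrm{dead}_j(S)-4\delta\Delta_j|S|$ tokens of $S$ are placed outside $T$. By (1), at least $\psi\Delta_j|S|-\mathrm{dead}_j(S)$ non-dead edges of $W_j$ join $S$ to $R\setminus T$. Adding $\theta_j$ times the second bound to the first gives
$$e_{H_j}(S,R\setminus T)\ge(\theta_j\psi-4\delta)\Delta_j|S|\ge96\theta_{j+1}\Delta_j|S|.$$

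Now suppose it is overloaded. Apply Lemma 3.2 with $\Lambda=(1+2\delta)\Delta_j$. Counting the tokens of $S$ gives
$$|T^+|\le(1+2\delta)|T|\le|S|+\min\{2\theta_j|S|,O(\eta N)\}.$$
Since $|T^+|\le(1+\delta)|T|$, it also gives $|T^+|\le(1-\delta/2)N$. Add or remove vertices to turn $S$ into a set $S'$ of size $|T^+|$. Then
$$e_{H_{j-1}}(S',R\setminus T^+)\le4\Delta_{j-1}\bigl(3\eta|S'|+\min\{2\theta_j|S'|,O(\eta N)\}\bigr).$$

If $|S'|>N/2$, then (1) bounds the left side below by $(\psi\delta/2-O(\eta))\Delta_{j-1}N$. This is impossible because $\eta=o(\psi\delta)$. So $|S'|\le N/2$, and $(S',T^+)$ is a violator. ∎

We also maintain *mirror* balancers and graphs $H'_j$, with the roles of the two sides exchanged.

### 5.3 Pruning

When a live vertex is deleted, we make it and an arbitrary vertex on the other side non-live. After a batch, we repeatedly update the witnesses and then the two balancers numbered $1$. Whenever a small degree or an overload yields a violator for $H_0$ or $H'_0$, we make its vertices non-live. When none is found, we update the other balancers in order. By Claim 5.3 and induction, their degree conditions hold and none is overloaded. So $H_J$ and $H'_J$ have no violators.

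To prove Lemma 5.2(1), suppose violators for $H_0$ have removed $p$ vertices per side, and violators for $H'_0$ have removed $p'$. By symmetry assume $p\ge p'$. Let $(S,T)$ be the union of the former violators. We had not given up before the last removal, so $p\le2n_B/3$.

Consider an edge $uv$ with $u\in S$ and $v\in R_0\setminus T$. Suppose it is not a dummy and was not killed by an edge deletion or by the handling of a vertex deletion. If $v$ was live when $u$ was removed, the edge is counted by the violator containing $u$. Otherwise it is counted by the earlier mirror violator containing $v$. Since $10\theta_1=\psi/10$, inequality (1) gives
$$\frac{\psi\Delta_0p}{2}\le O\!\left(t\log n+\Delta_0r+\frac{\Delta_0n_B}{k^3}\right)+\frac{\psi\Delta_0(p+p')}{10}.$$
Thus $p+p'\le\gamma(t/\Delta+r+n_B/k^3)$. If we give up, then $\eta\Delta_0n_B$ edges are dead, so $n_B$ itself obeys a bound of this form.

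By Lemma 3.1 and induction on $j$, each $H_j$ and $H'_j$ undergoes at most $\gamma\Delta n_B$ updates in total. Maintaining them takes $k\gamma\Delta n_B$ time.

### 5.4 Maintaining the Matching

By Lemma 3.1(4) and induction, each left vertex has at most $\gamma\sigma\Delta_J$ edges of $H_J$ into any class. The same holds for right vertices in $H'_J$. Also, a class contains at most $\gamma\sigma n_B$ vertices of the block, since all original degrees are at least $\Delta/\gamma$.

These factors $\gamma$ depend neither on $\sigma$ nor on the classes. Choose $\sigma$ so that $\gamma\sigma\log^4n\le\delta$. Then at most $\delta\Delta_J$ of these edges at any vertex lead into $Z$, and at least $n_B/2$ live vertices per side lie outside $Z$.

We keep the live vertices outside $Z$ in left-right pairs. Vertices that have no partner after an update are paired arbitrarily. A pair is *bad* if it was formed in this way or if its edge has been deleted.

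Form a digraph on the pairs. Each edge $uv$ of $H_J\cup H'_J$ with $u\in L$ and $u,v\notin Z$ gives an arc from the pair of $u$ to the pair of $v$. Degrees are $O(k^2)$. There are no violators, so every set $P$ of at most half the pairs has at least $9\delta\Delta_J|P|$ leaving arcs and at least that many entering arcs. This holds for every pairing, so Corollary 3.4 applies.

To fix a bad pair, take an arc to another pair and a path back. Around this cycle, match the left vertex of each pair to the right vertex of the next. This changes at most $\gamma$ pairs and creates no bad pair. In total $O(n_B+t+z)$ bad pairs arise, which completes the proof of Lemma 5.2. ∎

## 6 The Dynamic Maximal Matching Algorithm

### 6.1 The Framework

**Definition 6.1.** An *instance* has a vertex set contained in $[n]$, divided into *ordinary vertices* and *clients*. Its *edges* form a simple graph on the ordinary vertices. Its *arcs* lead from clients to other vertices of either type. It has parameters $(b,d,s,\mu)$ if:

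- every vertex has at most $b$ edges and at most $s$ incoming arcs;
- every client has between $d$ and $b$ outgoing arcs, at most $\mu$ of which share a head.

A *solution* is a vertex-disjoint set of edges and arcs that covers every client and at least one endpoint of every edge.

Without clients, a solution is a maximal matching.

Each instance starts with no edges or clients, and undergoes one *batch* per update of the input graph. A batch *touches* some vertices. A touched vertex may appear, disappear or change type, and all its edges and arcs are replaced. In addition, a batch may insert one edge, or delete one edge or arc.

The blocks built in Section 6.2 have an expansion bound that depends only on $n$ and $\varepsilon$. Let $\sigma$ be the corresponding value from Lemma 5.2. Fix a prime $q=n^{o(1)}$ with $q\ge\max\{2/\sigma,2^{\sqrt{\log n}}\}$. All our instances will satisfy
$$b\le n,\qquad d,s=n^{\pm o(1)}\frac b{k^3},\qquad\mu=n^{\pm o(1)}\frac b{k^{40}},\qquad d\ge q^4s.\tag{2}$$

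**Proposition 6.2.** *Let $I$ have $b\ge k^{50}$ and undergo $t$ batches with $r$ touches in total. Put $x=r+\mathrm{poly}(k)\,t/b$. We can maintain an instance with degree parameter $b/k$ that undergoes at most $\gamma kx$ touches. Given a solution of it that changes $z$ times, we can maintain a solution of $I$ that changes at most $\gamma z+\mathrm{poly}(k)\,bx$ times. The total time is $\mathrm{poly}(k)(z+bx)$.*

**Lemma 6.3.** *If $b<k^{50}$, a solution can be maintained under $t$ batches with $r$ touches in time $\mathrm{poly}(k)(r+t)$.*

Sections 6.2–6.4 prove the proposition and assume $b\ge k^{50}$.

### 6.2 Finding Blocks

A *weighting* $X$ on a vertex set $V$ gives nonnegative weights to edges and arcs inside $V$. In all our weightings, each single weight is at most $\mathrm{poly}(k)/b$. Let $\mathrm{in}(u)$, $\mathrm{out}(u)$ and $\mathrm{ed}(u)$ be the weights of the incoming arcs, outgoing arcs and edges at $u$. Their sum is the *degree* of $u$. The *width* of $X$ is the largest total weight between two vertices.

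For a vertex set $A$, define the *value*
$$\mathrm{val}_A(X)=\sum_{u\in V}\min\{\mathbf 1_A(u),\ \mathrm{out}(u)+\mathrm{ed}(u)-\mathrm{in}(u)\}.$$
It measures flow that starts in $A$ and follows arcs until it reaches edges. The value is at most $|A\cap V|$, and at most twice the total weight on edges. It is additive over components. Deleting weight $w$ decreases it by at most $2w$.

A block is *good* if:

- it has degree $\Delta=\Theta(bk^4)$ and consists of copies of edges and arcs of the instance, at most $\mathrm{poly}(k)$ of each;
- at most $\Delta/k^{10}$ copies join any two vertices, so that $n_B\ge k^9$;
- at least a $1/\mathrm{polylog}\,n$ fraction of each side is ordinary.

**Lemma 6.4.** *Let $X$ be a bipartite weighting on $V\neq\emptyset$ with degrees at most $1+o(1)$ and width $\tilde O(k^{-20})$. Suppose $\mathrm{val}_A(X)\ge\nu|V|$, where $\nu=1/\mathrm{polylog}\,n$. In time $\mathrm{poly}(k)\,b|V|$ we can find disjoint good blocks in $V$ that together contain at least $|V|/\mathrm{polylog}\,n$ vertices of $A$.*

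*Proof.* Some vertex has degree at least $\nu$, so $|V|\ge k^{19}$. Put $\delta=\nu/100$ and $\rho=\delta/8$.

*Decomposing a sample.* Put each vertex into $V'$ with probability $\rho$, and let $X'=X[V']/\rho$. By Fact 2.1, each of the three weights from any vertex into $V'$ is $\rho$ times its original weight, up to $\pm k^{-9}$. Likewise $|V'|=(1\pm o(1))\rho|V|$, and $X'$ has value at least $(1-o(1))\nu|V'|$.

Delete from $X'$ the vertices whose degree in $X$ is below $\delta$. Apply Theorem 2.2 and delete the weight between parts. These two steps cost at most $6\delta|V'|$ in value. Discard every part $C$ of value below $\nu|C|/2$. The remaining parts have total value at least $\nu|V'|/3$.

Recurse, with $\nu/2$, on the parts smaller than $|V|/k$. The recursion has constant depth. It remains to extend each larger part $C$ to a good block. By its value, $C$ contains at least $\nu|C|/2$ vertices of $A$ and at least $\nu|C|/5$ ordinary vertices on each side.

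*Making the parts regular.* Each $u\in C$ has $X$-weight at least $\delta/2$ into $V\setminus V'$. Scale these weights, by a factor at most $4/\delta$, so that they sum to $2-\deg_{X'[C]}(u)$. Let $y_C(w)$ be the scaled weight from $C$ to $w\notin V'$. Then $\sum_Cy_C(w)\le(4/\delta)\cdot2\rho=1$.

Attach each $w$ to at most one part. It chooses $C$ with probability $p=y_C(w)/2$ if $p\ge k^{-5}$, and with probability zero otherwise. If it is attached to $C$, divide its scaled weights to $C$ by $p$.

Every attached vertex now has degree exactly $2$, and the width is at most $k^{-14}$. The weight ignored because $p<k^{-5}$ is at most $2k^{-5}|V|\le2k^{-4}|C|$. By Fact 2.1, the degrees in $C$ are at most $2+k^{-6}$ and fall short of $2$ by $O(k^{-4}|C|)$ in total. So the two sides differ in size by $O(k^{-4}|C|)$. Each side has $\Omega(\nu|C|)$ attached vertices, and we remove a few of them to equalize the sides.

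*Expansion.* Let $\chi=n^{-o(1)}\le1$ be the expansion of $X'[C]$. Take a set with $a\le|C|/2$ vertices of $C$ and $a'$ attached vertices. The weight leaving it is at least $\max\{\chi a,\,2a'-3a\}=\Omega(\chi(a+a'))$. Every cut has such a side, so the extended part has expansion $\Omega(\chi)$.

Replacing each weight $w$ by $\lceil wbk^4\rceil$ copies gives a good block. ∎

**Lemma 6.5.** *Let $U$ be a set of at most $N$ ordinary vertices. In time $\mathrm{poly}(k)\,bN$ we can find disjoint good blocks, covering $\tilde O(N)$ vertices, such that:*

1. *the edges that meet $U$ and have both endpoints uncovered can be oriented with out-degree at most $s$;*
2. *all but $\tilde O(N/k^2)$ uncovered clients send at least half of their arcs to uncovered vertices.*

*Proof.* We use the following *normalization* twice. Let $Y$ be a weighting with degrees at most $1$ and width at most $k^{-36}$. Suppose $\mathrm{in}(u)\le\mathrm{out}(u)+\mathrm{ed}(u)$ for all $u\notin A$. Set $p_u=1$ on $A$, and $p_u=\max\{\deg_Y(u),k^{-4}\}$ elsewhere. Put $u$ on the left or on the right with probability $p_u/2$ each, and otherwise discard it. Keep the weights between opposite sides, multiplying those between $u$ and $v$ by $2/(p_up_v)$.

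The resulting bipartite weighting $X$ has width at most $k^{-27}$. Each of the three weights at a kept vertex $u$ is $1/p_u$ times its weight in $Y$, up to $\pm k^{-2}$. So degrees are at most $1+o(1)$, and
$$|V(X)|=O\Bigl(\log n+\sum_u p_u\Bigr),\qquad\mathrm{val}_A(X)\ge\mathrm{val}_A(Y)-|V(X)|/k.$$

We proceed in rounds, always working with uncovered vertices. The number of calls to Lemma 6.4 will be polylogarithmic, independently of a parameter $\alpha=1/\mathrm{polylog}\,n$ that we choose small enough.

*Step 1: select a dense part.* Take the graph of edges meeting $U$, and repeatedly remove vertices of degree below $s$. If nothing remains, the removal order gives (1) and we stop. Otherwise let the remaining graph $K$ have $m$ edges.

Assign each edge of $K$ to an endpoint of largest degree. For some $D$, the set $A^*$ of vertices with degree in $[D,2D)$ is assigned $\Omega(m/\log n)$ edges. Give these edges weight $1/(2D)\le1/s$. All degrees are at most $1$, and the value with respect to $A^*$ is $\Omega(m/(D\log n))$. The total weight is at most $|U|$, so $m/D=O(N\log n)$.

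Normalize this weighting. Since $|A^*|\le2m/D$ and $|V(K)|\le2m/s$, we have $\sum p_u=O(m/D)$. The result has width at most $k^{-37}$ and value at least $\nu$ per vertex, for some $\nu=1/\mathrm{polylog}\,n$. Repeatedly remove vertices of degree below $\nu/4$, which loses at most half the value. Call the result $X_0$ and its vertex set $A_0$. Then $|A_0|=\tilde O(N)$.

*Step 2: cover the clients that depend on it.* Let $A_{i+1}$ consist of the clients outside $A_0,\dots,A_i$ that send at least an $\alpha$ fraction of their arcs to $A_i$. Then $|A_{i+1}|\le|A_i|s/(\alpha d)\le|A_i|/2$.

Process the sets $A_i$ with $i\ge1$ in decreasing order of $i$. While processing $A_i$, we keep two invariants:

- for $1\le j\le i$, each vertex of $A_j$ has at least $\alpha d/2$ arcs to uncovered vertices of $A_{j-1}$;
- each vertex of $A_0$ has $X_0$-weight at most $\alpha$ into covered vertices.

While the uncovered part $A$ of $A_i$ has more than $N/k^2$ vertices, do the following. Start one unit of flow at each vertex of $A$. A vertex of $A_j$ with $j\ge1$ spreads its flow evenly over its arcs to uncovered vertices of $A_{j-1}$. A vertex of $A_0$ sends the flow arriving on its arcs one last step to uncovered vertices, in proportion to $X_0$.

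This flow is a weighting $Y$ with $\mathrm{val}_A(Y)=|A|$ and total weight $O(|A|\log n)$. By (2), its width is at most $k^{-36}$. Degrees outside $A$ are $O(s/(\alpha\nu d))\le\alpha^3$.

Normalize $Y$ to obtain $X$. Since $|A|>N/k^2$, we have $\sum p_u=O(|A|\log n)$. So Lemma 6.4 covers a $1/\mathrm{polylog}\,n$ fraction of $A$ by blocks.

Outside $A$ we have $p_u\le\alpha^3$. Fact 2.1 therefore lets the normalization also ensure two things. Each client in $A_1,\dots,A_i$ sends at most an $\alpha^2$ fraction of its arcs to $V(X)\setminus A$. Each vertex of $A_0$ has $X_0$-weight at most $\alpha^2$ into $V(X)$. There are fewer than $1/(2\alpha)$ calls, so the invariants persist.

*Step 3: cover the dense part.* Step 2 decreased the value of $X_0$ by at most $2\alpha|A_0|$. Apply Lemma 6.4 to what remains, with the set $A^*$. It covers $m/(D\,\mathrm{polylog}\,n)$ vertices of $A^*$, and so removes a $1/\mathrm{polylog}\,n$ fraction of the edges of $K$. Hence there are polylogarithmically many rounds.

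Every covered vertex belongs to one of the polylogarithmically many sets $A_i$ of these rounds. A client belonging to none of them sends less than an $\alpha$ fraction of its arcs to each. Each $A_i$ with $i\ge1$ leaves at most $N/k^2$ clients uncovered. This proves (2) of the lemma. For the running time, we inspect only the edges at $U$ and the arcs at the sets $A_i$. ∎

### 6.3 Maintaining One Layer

A *layer* turns an instance $I$ into an instance $I'$. It is started with a set $U$ of at most $N$ ordinary vertices, to which it applies Lemma 6.5.

**Promotion.** Each uncovered vertex of $U$ with at least $2d$ in-neighbors in the orientation is *promoted*. It becomes a client with arcs to $2d$ of these neighbors, and its edges are ignored. Such an arc disappears when the underlying edge is deleted or its head is touched. The vertex reverts to being ordinary when it is touched or has fewer than $d$ arcs left. Every vertex now has at most $2s$ incoming arcs.

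**Classes.** Give each $w\in[n]$ a distinct polynomial $f_w$ over $\mathbb F_q$, of degree at most $\log n$ and with zero constant term. Give each block vertex a random shift $a_w\in\mathbb F_q$, and put $a_w=0$ for other vertices. The $q^2$ *classes* are
$$\{w:f_w(\xi)+a_w=\zeta\},\qquad(\xi,\zeta)\in\mathbb F_q^2.$$
By Fact 2.1, every block vertex has at most $2\Delta/q\le\sigma\Delta$ block edges into each class. Also, class $(0,0)$ contains at least $n_B/(q\,\mathrm{polylog}\,n)$ ordinary vertices on each side of each block. Call these vertices *candidates*.

A uniformly chosen class contains a given vertex with probability $1/q$, and two given vertices with probability at most $(\log n)/q^2$. Take $m\ge d/2$ arcs of one client. The number with heads in the class has mean $m/q$, and second moment at most
$$m\mu/q+m^2(\log n)/q^2\le2m^2(\log n)/q^2.$$
By the Paley–Zygmund inequality,

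$(*)$ at least a $1/(8\log n)$ fraction of the classes contain the heads of at least $d/(4q)$ of these arcs.

We run Lemma 5.2 on each block, treating touched vertices as deleted. Once a block has lost $n_B/q^2$ vertices, we make all its vertices non-live. A vertex that ceases to be live is *released*.

**Pools and ports.** For each block, fix a balanced binary tree of vertex subsets. Its root is the whole block, and its leaves have between $q^2/16$ and $q^2/4$ vertices. Initially only the root is *open*. The open nodes without open children are the *pools*. To *split* a pool is to open its children.

Let $\kappa=\log^3n$. On each side of the block, every open node owns one *main port* and $\kappa$ *spare ports*. Ports are distinct live candidates taken from anywhere in the block, and a released port is replaced. At most $O(\kappa n_B/q^2)$ are needed, so the candidates never run out.

The live vertices that are not ports are *inner*. The set of inner vertices only shrinks.

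**Direct and indirect clients.** A non-inner client is *direct* until it has fewer than $d/4$ arcs to non-inner vertices. It is then *indirect* until it is touched in $I$. An indirect client *registers* $d$ of its arcs, and registers afresh whenever half of them have disappeared.

We split a non-leaf pool once more than $q^2s/2$ arc registrations since the start have had their heads in it. Thus every pool, including a leaf, receives at most $q^2s/2$ currently registered arcs.

The indirect clients are stored in buckets. When a bucket is rebuilt, each member chooses a class containing the heads of at least $d/(4q)$ of its registered arcs. By $(*)$ and greedy covering, $O(\log^2n)$ classes suffice for the bucket.

Among the client's registered arcs into its class, group those with inner heads by pool and side. A group is *heavy* if it has at least $q^2\mu/2$ arcs.

- If at least half of its registered arcs into the class are outside heavy groups, the client *keeps* those arcs.
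- Otherwise it picks a heavy group with probability proportional to its size. It *joins* that group's pool and reserves a spare port of the pool on the group's side.

The expected number of clients from one bucket that join a given pool is at most $(q^2s/2)/(d/(8q))\le1$. By Fact 2.1, each pool has $O(\log^2n)\le\kappa$ joiners over all buckets.

A client is removed and reinserted into the buckets when it registers, or when it has lost half of its kept arcs or half of its group. A joiner is also reinserted when its pool is split, loses an inner vertex, or loses a port.

**The instance $I'$.** Joiners and reserved spare ports are *hidden*. The instance $I'$ contains all vertices that are neither inner nor hidden, with all edges between its ordinary vertices. A direct client has its arcs to non-inner vertices. An indirect client has its kept arcs. Arcs whose heads are missing from $I'$ are redirected as follows.

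| Head | Redirected to |
|---|---|
| inner vertex | the main port of its pool on the same side |
| reserved spare port | the main port of its owner on the same side |
| joiner | the main port of the joined pool on the side opposite its group |

Every client has at least $d/(16q)$ arcs. A main port receives at most $q^2s/2+2s(2\kappa+1)$ arcs, of which at most $q^2\mu/2+\mu(2\kappa+1)$ come from one client. So $I'$ has parameters $(b,\,d/q^2,\,q^2s,\,q^2\mu)$.

**Lifting a solution.** Given a solution $M'$ of $I'$, first restore the original head of each redirected arc of $M'$. This covers at most one inner vertex on each side of each pool.

Next, greedily match each joiner that is still uncovered to an uncovered head of its group. This is possible because the group has at least $q^2/4>\kappa+1$ distinct heads.

Finally, use Lemma 5.2 to match the live vertices outside the following set $Z$. It contains:

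- the non-hidden ports, except for main ports that $M'$ covers by a redirected arc;
- the inner vertices and hidden ports covered in the first two steps.

The set $Z$ lies in class $(0,0)$ and the $O(\log^3n)$ chosen classes. To see that it is balanced in each block, start from the balanced set of all ports. Each joiner removes its spare port. It then either adds its mate on the same side or, if it was covered in the first step, removes the main port on the opposite side. Every other redirected arc exchanges a main port for a vertex on the same side.

The result is vertex-disjoint. It covers all inner and hidden vertices, and all vertices covered by $M'$. In particular it covers all clients, including the promoted ones. Every edge of $I$ missing from $I'$ has an inner, hidden or promoted endpoint. Hence we obtain a solution of $I$.

**Lemma 6.6.** *Starting a layer touches at most $\gamma N$ vertices and creates at most $\gamma N/k^2$ ports. Suppose $I$ then undergoes $t$ batches with $r$ touches, and $M'$ changes $z$ times. Put $x=r+\mathrm{poly}(k)\,t/b$. Then:*

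1. *$I'$ undergoes at most $\gamma(x+N/k^2)$ further touches;*
2. *the solution of $I$ changes at most $\gamma z+\mathrm{poly}(k)\,b(N+x)$ times;*
3. *the total time is $\mathrm{poly}(k)(z+b(N+x))$.*

*Proof.* At most $2sr+t$ arcs disappear from untouched clients. We bound each kind of event by $\gamma(x+N/k^2)$, using only the kinds listed before it.

- *Releases.* Lemma 5.2(1) gives the bound, since a single deletion removes at most $\mathrm{poly}(k)$ block edges. Abandoning blocks costs a further factor $O(q^2)$.
- *Reversions and registrations.* The exceptional clients of Lemma 6.5(2) account for $\tilde O(N/k^2)$ of these. Each other one is charged to a touch of the client, its release, or its loss of $d/4$ arcs.
- *Splits.* Each registered arc is counted at $O(\log n)$ tree nodes, and $d/s\le\gamma$.
- *New ports.* There are $O(\kappa)$ per block or split, and at most one per release. There are $\tilde O(N/k^9)$ blocks.
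- *Bucket insertions.* A registration causes one. A release, split or new port causes $O(\kappa)$. Every other insertion follows the loss of $d/(16q)\ge s$ kept arcs, or at least $\mu$ single deletions from a group.
- *Fresh choices of a class and group.* There are $O(\log n)$ per bucket insertion, amortized.

Taking $x=0$ gives the claims about the start. Each event, and each touch of $I$, touches $O(1)$ vertices of $I'$: the vertex concerned, its spare ports, and the main ports whose redirected arcs change. A single insertion or deletion is passed on as at most one such operation. This proves (1).

Each event takes $\mathrm{poly}(k)\,b$ time. Each event, touch, deletion or change of $M'$ causes $O(\kappa)$ changes to $Z$ and to the first two steps of the lifting. Lemmas 5.2 and 6.5 now give (2) and (3). ∎

### 6.4 Reducing the Degree: Proof of Proposition 6.2

Let $\ell=\lfloor1/\varepsilon\rfloor+1$, $N_i=n/k^{i-1}$ and $b'=b/(3k\ell)$. We stack $\ell$ layers. Layer $i$ has parameter $N_i$ and turns $I_{i-1}$ into $I_i$, where $I_0=I$. A layer that is switched off acts as the identity, and initially all are off.

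Each ordinary vertex of $I_i$ is *hot* or *cold*. In $I_0$ all are hot. In the other instances all are initially cold. We maintain the following invariant.

> $I_i$ has at most $N_{i+1}$ hot vertices, and each cold vertex has at most $3ib'$ cold neighbors.

**Starting a layer.** Layer $i$ takes $U$ to be the hot set of $I_{i-1}$. Let $U^-$ consist of the uncovered, unpromoted vertices of $U$. Each of them has at most $2d+s\le b'$ uncovered neighbors.

In $I_i$, we declare hot the ports and the uncovered ordinary vertices with more than $b'$ neighbors in $U^-$. By Lemma 6.6 and (2), there are at most $\gamma N_i/k^2\le N_{i+1}/2$ of these. Every other ordinary vertex is cold, and has at most $(3i-2)b'$ cold neighbors.

**Restarting.** Afterwards, an ordinary vertex of $I_i$ becomes hot when it is touched or has received $b'$ edge insertions. We count all touches of $I_i$ and all vertices made hot by insertions.

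Each batch passes through the layers in order. If the count of layer $i$ since its last start exceeds $N_{i+1}/2$, we switch off layers $\ell,\dots,i$ and then start layers $i,\dots,\ell$ in order. This preserves the invariant. Since $N_{\ell+1}<1$, every vertex of $I_\ell$ has at most $3\ell b'=b/k$ edges.

Changes caused by switching layers off or on pass only through layers that are off. So they are not multiplied on their way to $I_\ell$.

**Accounting.** Let $r_i$ be the total count of layer $i$ over all time, excluding changes caused by switching, and let $r_0=r$. Let $c_i$ be $N_i$ times its number of starts, and let $c_0=0$. The restart rule and Lemma 6.6 give
$$c_i\le c_{i-1}/k+2kr_i,\qquad r_i\le\gamma(r_{i-1}+x+c_i/k^2).$$
Substitute the first inequality into the second and use $\gamma=o(k)$. Induction over the constantly many layers gives $r_i\le\gamma x$ and $c_i\le\gamma kx$.

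The input and output of a layer differ only at vertices that it has touched at or since its start. Hence $I_\ell$ undergoes at most $\gamma\sum_i(r_i+c_i)\le\gamma kx$ touches, including those caused by switching. Summing Lemma 6.6 gives the required bounds on time and on changes to the solution.

**Thinning the arcs.** Let $(b,d,s,\mu)$ now denote the parameters of $I_\ell$. Store its clients in buckets. When a bucket is rebuilt, each member takes $d$ of its arcs and retains each with probability $1/k$. This counts as a touch of that client.

By Fact 2.1, a client retains between $d/(2k)$ and $2d/k$ arcs, at most $2\mu/k$ of which share a head. Each vertex receives at most $2s/k$ retained arcs per bucket. Reinsert a client when it is touched in $I_\ell$ or has fewer than $d/(4k)$ retained arcs.

The resulting instance has parameters $(b/k,\,d/(4k),\,qs/k,\,2\mu/k)$, and its solutions are solutions of $I_\ell$. A touch destroys at most $qs/k\le d/(4k)$ retained arcs of other clients. So the number of touches grows by a factor $O(\log n)$, plus $\tilde O(kt/d)$. Each costs $\tilde O(b)$ time. ∎

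### 6.5 Small Degrees: Proof of Lemma 6.3

We let every client *hold* two distinct heads of its arcs, with no vertex held twice.

To maintain the holdings, form a digraph in which each held vertex is marked and has a copy of every outgoing arc of its holder. In-degrees are at most $2s$. So every set $S$ of marked vertices has at least $(d-2s)|S|\ge|S|$ leaving arcs, and Lemma 3.3 applies with $\Delta=b$ and $\phi=1/b$.

A client that lacks a vertex picks any of its heads $w_0$ and obtains a path $w_0,\dots,w_m$ to an unheld vertex. For each $i<m$, the holder of $w_i$ exchanges it for $w_{i+1}$. The client then takes $w_0$. This costs $\mathrm{poly}(k)$ amortized time.

In the digraph of holdings, clients have out-degree $2$ and all in-degrees are at most $1$. So every client is within distance $O(\log n)$ of an ordinary vertex. A change of holdings affects these distances only at $O(\log n)$ ancestors, so they can be maintained in polylogarithmic time per change.

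Let each client point to a vertex that it holds and that is closer to an ordinary vertex. The pointers form disjoint paths of length $O(\log n)$, each ending at an ordinary vertex. Taking alternate arcs from the start of each path covers all clients.

Finally, maintain a maximal matching on the uncovered ordinary vertices by scanning neighbors. This costs $\tilde O(b)$ time per change. ∎

### 6.6 Wrapping Up: Proof of Theorem 1.1

The input graph is an instance with no clients and no touches. Give it the parameters $b=n$, $s=n/k^3$, $\mu=n/k^{40}$ and $d=q^Cs$, for a large constant $C=C(\varepsilon)$. Apply Proposition 6.2 until $b<k^{50}$, which takes at most $1/\varepsilon$ applications. Then apply Lemma 6.3.

There are constantly many layers and thinning steps, and each changes $d/b$, $s/b$ and $\mu/b$ by a factor of at most $q^2$. So (2) holds throughout if $C$ is large enough.

The instances do not depend on the solutions. For each update, we first update all instances from first to last, and then all solutions from last to first. Initialization only allocates arrays.

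Suppose the instance with $b_j=n/k^j$ undergoes $r_j$ touches during $t$ updates. Then $r_0=0$, and Proposition 6.2 gives
$$b_{j+1}r_{j+1}\le\gamma\bigl(b_jr_j+\mathrm{poly}(k)\,t\bigr).$$
Hence $b_jr_j\le\mathrm{poly}(k)\,t$ for all $j$.

Let $z_j$ be the number of changes to the solution of this instance. For the last instance, Lemma 6.3 gives $z_j\le\mathrm{poly}(k)\,t$. For the others, $z_j\le\gamma z_{j+1}+\mathrm{poly}(k)\,t$.

Only factors $n^{o(1)}$ are compounded in these two recurrences, and only constantly often. The total time is therefore $\mathrm{poly}(k)\,t=n^{O(\varepsilon)}t$, with an absolute constant in the exponent. Rescaling $\varepsilon$ proves the theorem. ∎

## 7 Open Problems

**Polylogarithmic Update Time.** Can the bound be improved to $\mathrm{polylog}\,n$, even with randomization against an adaptive adversary? Faster expander routines alone would not suffice for our approach, since path lengths and other losses multiply across layers.

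**Worst-Case Bounds.** Restarting a layer may change a large part of the matching at once. Can a maximal matching be maintained deterministically with $n^{o(1)}$ worst-case update time?
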